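\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem*{thprinc}{Main theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\theequation}{\thesubsection.\Alph{equation}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\D}{\mathbb D}
\newcommand{\Fl}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sp}{\mathrm{Sp}_{2g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\HH}{\mathrm H}

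\title{The $q$-expansion principle and bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the relations between the $p$-adic valuations of the Fourier
expansions of a Siegel modular form at the various cusps, for an arbitrary level
at $p$. Once divided by the weight, these valuations fill out the same convex set
as those of homogeneous polynomials on the Lagrangian Grassmannian over $\Z_p$.
We deduce the optimal bound for the denominators, at any cusp, of a form which is
integral at infinity. It is completely explicit in genus two.
\end{abstract}

\maketitle

Let $g\geq 2$ be an integer, $p$ a prime number and $\Gamma$ a congruence subgroup
of $\Sp(\Z)$. Fix embeddings of $\overline\Q$ in $\mathbb C$ and in $\Cp$, and
normalise the valuation by $v(p)=1$. Write $M_k(\Gamma)$ for the space of Siegel
modular forms of weight $k$ and level $\Gamma$ with algebraic Fourier
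coefficients, with scalars extended to $\Cp$. For $f\in M_k(\Gamma)$, let $v(f)$ be
the infimum of the valuations of its Fourier coefficients. The expansions of $f$ at
the other cusps are those of the forms
\[
(f|\gamma)(\tau)=\det(C\tau+D)^{-k}f(\gamma\tau),\qquad
\gamma=\begin{pmatrix}A&B\\ C&D\end{pmatrix}\in\Sp(\Z).
\]
If the level is prime to $p$, the minimal compactification of Faltings and Chai
\cite{FC} has an irreducible special fibre, and $v(f|\gamma)$ does not depend on
$\gamma$. This is the \emph{$q$-expansion principle}. If $p$ divides the level, the
special fibre is in general reducible and the principle fails. At parahoric level,
Stroh \cite{St} constructed the minimal compactification over $\Z_p$ and showed
that integrality can be tested on the expansions at \emph{all} the cusps. There
remains the question which the principle answers at good primes: how do the
numbers $v(f|\gamma)$ constrain one another?

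In this article we answer this question for every $\Gamma$, in terms which no longer
involve modular forms. Let $\Fl$ be the Lagrangian Grassmannian of $\Sp$. A point of
$\Omega=\Fl(\Z_p)$ is a $2g\times g$ matrix $x=\binom AC$ over $\Z_p$, of rank $g$
modulo $p$, with ${}^t\!AC$ symmetric, taken modulo the right action of
$\GL_g(\Z_p)$. The first $g$ columns of $\gamma\in\Sp(\Z)$ define a point
$x_\gamma\in\Omega$. Let $\Gamma_p$ be the closure of $\Gamma$ in $\Sp(\Z_p)$, and let
\[
\mathfrak C=\Gamma_p\backslash\Omega
\]
be the finite set of its orbits. Each orbit $c$ contains some $x_\gamma$, and
$v(f|\gamma)$ depends only on $c$. Finally, let $V_l=\HH^0(\Fl_{\Cp},\cO(l))$ be the
space of homogeneous polynomials of degree $l$ in the maximal minors of $x$. To
nonzero elements $f\in M_k(\Gamma)$ and $P\in V_l$, with $k,l\geq1$, we attach the
vectors $\nu(f)$ and $\nu(P)$ of $\R^{\mathfrak C}$ with coordinates
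\[
\nu_c(f)=\frac1k\,v(f|\gamma)\quad(x_\gamma\in c),\qquad\qquad
\nu_c(P)=\frac1l\,\min_{x\in c}v(P(x)).
\]
We obtain the following result, proved as Theorem~\ref{thMain}.

\begin{thprinc}
The set of the vectors $\nu(f)$, for $f$ a modular form of level $\Gamma$, and the
set of the vectors $\nu(P)$, for $P$ a homogeneous polynomial on $\Fl$, have the same
closure in $\R^{\mathfrak C}$.
\end{thprinc}

Thus a linear inequality between the $\nu_c$ holds for all modular forms of all
weights if and only if it holds for all polynomials. In particular it is
insensitive to the level away from $p$. As an application, we find in
Theorem~\ref{thDen} the optimal bound for the denominators at each cusp of a form
which is integral at infinity. The bound involves constants $\delta_r(p)$, which
measure the leading coefficients of integer-valued polynomials on symmetric
$r\times r$ matrices. Here is the case of the worst cusp.

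\begin{corintro}
Let $f$ be a Siegel modular form of genus $g$ and weight $k$ for the principal
congruence subgroup $\Gamma(M)$. If the Fourier coefficients of $f$ are algebraic
integers, then so are those of
\[
\Big(M^g\prod_{p\mid M}p^{\,\delta}\Big)^{k}\;f|\gamma
\]
for all $\gamma\in\Sp(\Z)$ and all rational exponents $\delta\geq\delta_g(p)$. At no
prime can the exponent be taken smaller than $\delta_g(p)$. One has
\[
\delta_2(p)=\frac{p+1}{p(p-1)}
\qquad\text{and}\qquad
\sum_{i=1}^g\frac1{p^i-1}\;\leq\;\delta_g(p)\;<\;\frac p{(p-1)^2}\quad\text{for all }g .
\]
\end{corintro}

Note that $\delta_g(p)$ stays bounded as $g$ grows, whereas a product of $g$ modular
curves would suggest $g/(p-1)$. We do not have a closed formula for $\delta_g(p)$
when $g\geq3$; the two bounds differ by less than $2/((p-1)^2(p+1))$. Optimality
always refers to the collection of all weights, and we only consider scalar weights.

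In genus one the constant is $1/(p-1)$. This goes back to Deligne and Rapoport
\cite[VII.3.20]{DR}; see \cite{Zy} for general levels and \cite{CNS} for finer
results on newforms. These works rely on the explicit geometry of modular curves or
on local Whittaker functions. In higher genus, valuations at the cusps of
$\Gamma_0(p)$ appear in the study of congruences, for instance in \cite{BKN}, but we
know of no earlier optimal bound.

The proof uses no explicit integral model at bad level. Its first ingredient is the
Hodge--Tate period map of Scholze \cite{Sch}. Approximating Hodge--Tate periods by
classical forms is an idea of Scholze, developed by Pilloni and Stroh \cite{PS}, and
our passage from polynomials to forms is a variant of it. The main new point is the
converse, namely that modular forms can do no better than polynomials. For this we
show that the period map preserves Monge--Amp\`ere measures, and we use the
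non-archimedean pluripotential theory of \cite{BE,BGM,BJ}.

\subsection*{Plan of the article}

In the first part, we recall the results we need on semipositive metrics and on the
period map, and we interpret $v(f|\gamma)$ as a supremum norm.

In the second part, we compare metrics and measures on the minimal compactification
with those on $\Fl$. For this we approximate the period map locally by finite
morphisms.

In the third part, we prove the main theorem.

In the fourth part, we study the extremal problem for polynomials which governs
denominators.

\section{Reminders on metrics and on the period map}

We put $d=g(g+1)/2$ and $|a|=p^{-v(a)}$. Logarithms are in base $p$. Varieties over
$\Cp$ are identified with their Berkovich spaces \cite{Be}. We write $\cH(y)$ for the
completed residue field of a point $y$, and $\kappa(y)$ for the residue field of
$\cH(y)$.

\subsection{Semipositive metrics}

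Let $Y$ be an integral projective variety of dimension $d$ over $\Cp$, and $L$ an
ample line bundle with a continuous metric $\|\cdot\|$. A \emph{Fubini--Study
function} is a function
\[
\varphi=\frac1l\log\max_{0\leq i\leq s}\|t_i\| ,
\]
where the $t_i\in\HH^0(Y,L^l)$ have no common zero. A function is \emph{psh} if it is
a uniform limit of Fubini--Study functions. Both classes are stable under finite
maxima. We say that $\varphi$ is \emph{nef} if, for some $l\geq1$, the metric
$\|\cdot\|p^{-l\varphi}$ on $L^l$ comes from a model $(\mathcal Y,\mathcal L)$ with
$\mathcal L$ nef on the special fibre. Fubini--Study functions are nef, and nef
functions are psh \cite[Th.~7.8]{BE}.

A psh function $\varphi$ has a Monge--Amp\`ere measure $\mu_\varphi$, which we
normalise to have mass one. It is compatible with direct images by finite
surjective morphisms. If $\varphi$ is nef, one may choose $\mathcal Y$ with reduced
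special fibre, and then
\begin{equation}\label{eqMA}
\mu_\varphi=\frac1{l^d\,(L^d)}\sum_E(\mathcal L^d\cdot E)\,\delta_{y_E}.
\end{equation}
Here $E$ runs through the irreducible components of the special fibre, and $y_E$ is
the unique point reducing to the generic point of $E$. The field $\kappa(y_E)$ is the
function field of $E$. We refer to \cite[\S1]{BGM} for this theory.

Put $\|t\|_{n\varphi}=\sup_Y\|t\|p^{-n\varphi}$ for $t\in\HH^0(Y,L^n)$. This norm
induces a norm $\det\|\cdot\|_{n\varphi}$ on the determinant of $\HH^0(Y,L^n)$. The
next statement combines the Hilbert--Samuel formula \cite[Th.~A]{BE} with the
concavity of the energy \cite[\S1.6]{BGM}.

\begin{theorem}\label{thHS}
If $\varphi$ and $w$ are psh, then
\[
\lim_{n\to\infty}\ \frac1{n\dim\HH^0(Y,L^n)}\,
\log\frac{\det\|\cdot\|_{n\varphi}}{\det\|\cdot\|_{nw}}
\;\leq\;\int_Y(w-\varphi)\,\mu_\varphi .
\]
\end{theorem}

Suppose now that $0$ is a Fubini--Study function. The $\Q$-linear combinations of
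Fubini--Study functions are then the \emph{model functions}; they are dense in the
continuous functions \cite[\S5]{BE}. The following is the \emph{orthogonality
property}. It is deduced from \cite{BE,BGM} in \cite[Ex.~2.20]{BJ}, over any
non-archimedean field and with no hypothesis on the continuity of envelopes. One
passes from the nef functions used there to Fubini--Study functions by uniform
approximation.

\begin{theorem}\label{thOrth}
Let $\psi$ be a model function and $\varepsilon>0$. There is a Fubini--Study function
$\varphi_0<\psi$ such that every Fubini--Study function $\varphi$ with
$\varphi_0\leq\varphi<\psi$ satisfies
$\int_Y(\psi-\varphi)\,\mu_\varphi\leq\varepsilon$.
\end{theorem}

\subsection{The period map}

Let $N\geq3$ be prime to $p$. For $m\geq0$, let $X_m$ be the minimal compactification
over $\Cp$ of the connected Siegel variety of level $\Gamma(Np^m)$. Its Hodge bundle
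$\omega$ is ample, and $\HH^0(X_m,\omega^k)=M_k(\Gamma(Np^m))$. Let $X_\infty$ be the
compact space $\varprojlim X_m$, and let $K_m$ be the kernel of
$\Sp(\Z_p)\to\Sp(\Z/p^m\Z)$, so that $X_m=K_m\backslash X_\infty$. The group
$\Sp(\Z)$ acts on the tower, and $\gamma^*f=f|\gamma$.

Let $\Delta_J\in V_1$ be the maximal minor with rows $J\subset\{1,\dots,2g\}$. If $J$
contains exactly one element of each pair $\{i,g+i\}$, the open set
$\{\Delta_J\neq0\}$ is the affine space of symmetric matrices. We call these $2^g$
open sets the \emph{charts}, and write $\D_J(R)$ for the closed polydisc of radius
$R$ in the chart $J$. The $\D_J(1)$ cover $\Fl$.

\begin{theorem}[{\cite[\S3.3, in particular Th.~3.3.18]{Sch}}]\label{thSch}
The space $X_\infty$ is the set of rank one points of a perfectoid space, equipped
with a morphism $\pi$ to $\Fl$ and an isomorphism $\pi^*\cO(1)\simeq\omega$. Both are
$\Sp(\Q_p)$-equivariant and independent of the level $N$ structure. Moreover:
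\begin{enumerate}
\item[(i)] $\pi$ sends an abelian variety with trivialised Tate module to its
Hodge--Tate filtration;
\item[(ii)] $\pi^{-1}(\Omega)$ is the inverse image of the ordinary locus
$X_0^{\mathrm{ord}}\subset X_0$, where the Hasse invariant is a unit;
\item[(iii)] for $m$ large, $\pi^{-1}(\D_J(1))$ is the inverse image of an affinoid
$U_{J,m}(1)\subset X_m$, and its functions are the uniform limits of functions on the
$U_{J,m}(1)$.
\end{enumerate}
\end{theorem}

By equivariance under the diagonal torus, (iii) also holds for $\D_J(p^2)$ and
$\D_J(p^4)$, with affinoids $U_{J,m}(p^2)$ and $U_{J,m}(p^4)$. It extends to sections
of $\omega^l$, since these form a finite projective module over an affinoid.

We give $\cO(1)$ the metric for which $\max_J\|\Delta_J\|=1$. Its inverse image by
$\pi$ is invariant under $\Sp(\Z_p)$, and defines a continuous metric $\|\cdot\|$ on
$\omega$ over every $X_m$. These will be our reference metrics.

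\subsection{Fourier expansions}

The Fourier expansion of a modular form is its value on Mumford's abelian scheme,
with respect to the canonical generator $\eta$ of $\omega$ \cite[V.1]{FC}. This scheme
and its level structures are defined over the union of the rings
\[
\cO_{\Cp}[[q_1^{1/Np^m},\dots,q_d^{1/Np^m}]][1/q_1\cdots q_d].
\]
The Gauss norm of this ring is multiplicative, so it defines a point
$\xi\in X_\infty$. We write $\xi_m$ for its image in $X_m$. The $p$-divisible group at
$\xi$ is an extension of an \'etale group by $\mu_{p^\infty}^g$, and the first $g$
vectors of the level structure span the Tate module of $\mu_{p^\infty}^g$. Hence
$\pi(\xi)=x_1=\binom10$ by (i). We scale the isomorphism $\pi^*\cO(1)\simeq\omega$ so
that $\|\eta\|(\xi)=1$. By equivariance,
\begin{equation}\label{eqGauss}
\pi(\gamma\xi)=x_\gamma\qquad\text{and}\qquad
\log\|f\|(\gamma\xi)=-v(f|\gamma)\qquad(\gamma\in\Sp(\Z)).
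\end{equation}

By the $q$-expansion principle in level $N$, the point $\xi_0$ is the one reducing to
the generic point of the irreducible special fibre of the Faltings--Chai model of
$X_0$. It is therefore fixed by $\Sp(\Z)$, and it is the only point of the Shilov
boundary of the affinoid $X_0^{\mathrm{ord}}$. For the metric of this model, every
section of $\omega^b$ has its maximum at $\xi_0$. Since two continuous metrics are
comparable, there is a constant $\Lambda_0$ such that
\begin{equation}\label{eqLevelN}
\sup\|t\|\leq p^{\,b\Lambda_0}\,\|t\|(\gamma\xi)
\qquad\text{for all } b,\ t\in M_b(\Gamma(N)),\ \gamma\in\Sp(\Z).
\end{equation}

\begin{proposition}\label{propSup}
Let $m\geq1$, $f\in M_k(\Gamma(Np^m))$ and $\gamma\in\Sp(\Z)$. The maximum of
$\log\|f\|$ on $\pi^{-1}(K_mx_\gamma)$ is $-v(f|\gamma)$.
\end{proposition}

\begin{proof}
We may assume $\gamma=1$. For $m'\geq m$, let $X_{m'}^{\mathrm{ord}}$ be the inverse
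image of $X_0^{\mathrm{ord}}$. If $h$ is a function on this affinoid, the coefficients
of $\prod_\sigma(T-\sigma h)$, where $\sigma$ runs through $\Sp(\Z/p^{m'}\Z)$, have
their maxima at $\xi_0$. Hence $|h|$ has its maximum at one of the points
$\sigma\xi_{m'}$.

By (ii), the image $O$ of $\pi^{-1}(K_mx_1)$ in $X_{m'}^{\mathrm{ord}}$ is open and
closed. By (iii), for $m'$ large, the minor $\det A$ is approximated by a section $t$
of $\omega$ with $\|t\|=1$ on $O$. Take $h=f/t^k$ on $O$ and $h=0$ elsewhere. We see
that the maximum of $\|f\|$ on $O$ is attained at a point $\sigma\xi_{m'}$ with
$\sigma x_1\in K_mx_1$.

It remains to show that the stabiliser $H$ of $\xi_m$ in $\Sp(\Z/p^m\Z)$ is the whole
parabolic subgroup fixing $x_1$. The group $H$ is the image of the Galois action on
the $p^m$-torsion of the abelian variety over $\cH(\xi_0)$. It is contained in the
parabolic subgroup, and it maps onto the Levi quotient $\GL_g(\Z/p^m\Z)$ because the
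Igusa tower is irreducible \cite[V.7]{FC}. It contains the unipotent radical, because
the translations $\tau\mapsto\tau+NS$, with $S$ integral, multiply Fourier
coefficients by roots of unity.
\end{proof}

If $\Gamma\supset\Gamma(Np^m)$, then $\Gamma_p=\Gamma K_m$. The proposition shows that
$\nu_c(f)$ is well defined for $f\in M_k(\Gamma)$, and that
\begin{equation}\label{eqNu}
-\nu_c(f)=\max_{\pi^{-1}(c)}\ \frac1k\log\|f\|,
\qquad\text{while}\qquad
-\nu_c(P)=\max_c\ \frac1l\log\|P\| .
\end{equation}

\section{Proportionality}

In this part we fix a Fubini--Study function
$\varphi=\frac1l\log\max_{0\leq i\leq s}\|P_i\|$ on $\Fl$, and we put
$\varepsilon_\varphi=\min_\Fl\max_i\|P_i\|>0$. The function $\varphi$ does not change if
the $P_i$ are modified by sections of norm less than $\varepsilon_\varphi$. Hence
$\varphi$ is invariant under $K_m$ for $m$ large, and so is any model function on
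$\Fl$. If $h$ is a $K_m$-invariant function on $\Fl$, we regard $h\circ\pi$ as a
function on $X_m$.

\subsection{Inverse images of metrics}

Let $y$ be a point of a variety of dimension $d$, and $t=(t_0,\dots,t_s)$ a family of
local sections of a line bundle, not all zero at $y$. The point
$[t(y)]\in\mathbb P^s(\cH(y))$ reduces to a point of $\mathbb P^s(\kappa(y))$. Let
$W\subset\mathbb P^s_{\overline{\mathbb F}_p}$ be the closure of its image. We put
\[
e(y,t)=[\kappa(y):\overline{\mathbb F}_p(W)]\cdot\deg W
\]
if $\dim W=d$, and $e(y,t)=0$ otherwise.

Suppose that, in the situation of \eqref{eqMA}, the reductions of the $t_i$ are global
sections which generate $\mathcal L$ on the special fibre. Then
$(\mathcal L^d\cdot E)=e(y_E,t)$. Moreover $e(y,t)=0$ at every other point, since its
reduction is not a generic point. In particular
\begin{equation}\label{eqMAF}
\mu_\varphi=\frac1{l^d\,(\cO(1)^d)}\sum_{x\in\Fl}e(x,P)\,\delta_x .
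\end{equation}

For $m$ large, Theorem~\ref{thSch} provides sections $t_{J,i}$ of $\omega^l$ on
$U_{J,m}(1)$ such that $\|t_{J,i}-\pi^*P_i\|<\varepsilon_\varphi$. The reduction of
$[t_J(y)]$ equals that of $[\pi^*P]$ at any point of $X_\infty$ above $y$. So
$e(y,t_J)$ does not depend on $J$, and we denote it by $e(y,t)$.

\begin{proposition}\label{propPsh}
If $\varphi$ is invariant under $K_m$, then $\varphi\circ\pi$ is psh on $X_m$. For $m$
large it is nef, and
\begin{equation}\label{eqMAX}
\mu_{\varphi\circ\pi}=\frac1{l^d\,(\omega^d)}\sum_{y\in X_m}e(y,t)\,\delta_y .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $m$ is large. On $U_{J,m}(1)$ we have
$\max_i\|t_{J,i}\|=p^{\,l\varphi\circ\pi}$. For the metric
$\|\cdot\|p^{-l\varphi\circ\pi}$, the section $t_{J,i}$ thus has norm one on the
rational domain where it dominates the others. These finitely many affinoids cover
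$X_m$, so the metric comes from a model $(\mathcal X,\mathcal L)$ \cite[\S2]{GM}.
Passing to a dominating model, we may assume that the special fibre is reduced and that
each $U_{J,m}(1)$ is the tube of an open subset of it.

The $t_{J,i}$ have norm at most one, hence reduce to sections of $\mathcal L$ on these
open subsets. The differences $t_{J,i}-t_{J',i}$ have norm less than one, hence reduce
to zero. We obtain global sections which generate $\mathcal L$ on the special fibre.
Therefore $\mathcal L$ is nef, and \eqref{eqMAX} follows from \eqref{eqMA}.

In general, $\varphi\circ\pi$ is psh on $X_{m'}$ for some $m'\geq m$, and invariant
under $K_m/K_{m'}$. It is then a uniform limit of Fubini--Study functions defined by
families $(f_i)$ which are stable under this finite group. The elementary symmetric
functions $\sigma_j$ of such a family are forms on $X_m$, and
$\max_i\|f_i\|=\max_j\|\sigma_j\|^{1/j}$. So $\varphi\circ\pi$ is psh on $X_m$.
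\end{proof}

\subsection{Direct images of measures}

The fibres of $\pi$ can have positive dimension. Nevertheless $\pi$ behaves towards
Monge--Amp\`ere measures like a finite morphism.

\begin{proposition}\label{propMA}
Let $h$ be a continuous function on $\Fl$. If $\varphi$ and $h$ are invariant under
$K_m$, then
\[
\int_{X_m}(h\circ\pi)\,\mu_{\varphi\circ\pi}=\int_\Fl h\,\mu_\varphi .
\]
\end{proposition}

\begin{proof}
The left side does not change when $m$ increases. Fix a chart $J$, which we omit from
the notation, and a real number $0<\theta<1$. For $m$ large, approximate the $d$
coordinates of $\pi$ within $\theta$ by functions on $U_m(p^4)$. They define a morphism
$U_m(p^4)\to\D(p^4)$, for which the inverse image of $\D(p^2)$ is $U_m(p^2)$. Let
\[
\rho:U_m(p^2)\longrightarrow\D(p^2)
\]
be its restriction. The affinoid $U_m(p^4)$ is a neighbourhood of $U_m(p^2)$ in the
proper variety $X_m$. So $\rho$ is a morphism of affinoids without boundary, and is
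therefore finite \cite[2.5.13 and 3.1.3]{Be}. Let $\deg\rho$ be its generic degree.

Let $x\in\D(p^2)$ be such that $\kappa(x)$ has transcendence degree $d$. Then $x$ lies
in no proper analytic subset. As we are in characteristic zero, the fibre of $\rho$ at
$x$ is \'etale of degree $\deg\rho$ over $\cH(x)$. The field $\cH(x)$ has a divisible
value group, and its finite extensions have no defect, by the Grauert--Remmert
stability theorem (see \cite[\S6.3]{Te}). Hence
\begin{equation}\label{eqStable}
\sum_{\rho(y)=x}[\kappa(y):\kappa(x)]=\deg\rho .
\end{equation}

In the chart, the $P_i$ are polynomials with no common zero on $\D(p^2)$. If $\theta$ is
small enough, $[\rho^*P]$ and $[\pi^*P]$ thus have the same reduction at every point.
It follows that $e(y,t)$ and $e(x,P)$ vanish together for $x=\rho(y)$, and that
otherwise $e(y,t)=[\kappa(y):\kappa(x)]\,e(x,P)$. Formulas \eqref{eqMAF},
\eqref{eqMAX} and \eqref{eqStable} give
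\begin{equation}\label{eqPush}
\rho_*\big(\mu_{\varphi\circ\pi}|_{U_m(p^2)}\big)=\alpha\cdot\mu_\varphi|_{\D(p^2)},
\qquad \alpha=\frac{\deg\rho\cdot(\cO(1)^d)}{(\omega^d)} .
\end{equation}

We claim that $\alpha=1$. We may choose $\theta$ and $m$ so that \eqref{eqPush} also
holds for the function $0$, defined by the family of all maximal minors. For this
family, $e\neq0$ forces $W$ to be the whole special fibre of $\Fl$, and hence
$\|\Delta_J\|=1$. The two probability measures are then carried by $U_m(1)$ and
$\D(1)$. Comparing masses proves the claim.

Write now $h=\sum_Jh_J$, with $h_J$ continuous and supported in $\D_J(p^2)$. Let
$\varepsilon>0$. If $\theta$ is small, then
$|h_J\circ\pi-h_J\circ\rho_J|\leq\varepsilon$ on $\pi^{-1}(\D_J(p^2))$. Indeed this is
clear for the absolute value of a polynomial, and such functions generate a dense
subalgebra of the continuous functions on $\D_J(p^2)$. So $h\circ\pi$ differs by at
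most $2^g\varepsilon$ from the sum of the functions $h_J\circ\rho_J$, extended by zero.
By \eqref{eqPush}, the integral of this sum is $\int h\,\mu_\varphi$.
\end{proof}

\section{Valuations at the cusps}

We fix $N$ and $m\geq1$ with $\Gamma\supset\Gamma(Np^m)$. We shall use the following
consequence of the infinitude of the residue field. Given finitely many vectors $t_i$
in a $\Cp$-vector space and finitely many ultrametric norms, some linear combination
$t$ of the $t_i$ satisfies $|t|=\max_i|t_i|$ for each of these norms. We call $t$ a
\emph{generic combination}.

\subsection{From polynomials to modular forms}

\begin{proposition}\label{propPtoF}
Let $P\in V_l$ be nonzero and $\varepsilon>0$. There are $k\geq1$ and
$f\in M_k(\Gamma)$ such that $|\nu_c(f)-\nu_c(P)|\leq\varepsilon$ for all
$c\in\mathfrak C$.
\end{proposition}

\begin{proof}
Each orbit is Zariski dense, so the $\nu_c(P)$ are finite. Let $R$ be an integer larger
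than all of them. The Fubini--Study function $\max(\frac1l\log\|P\|,-R)$ has finitely
many translates under $\Gamma_p$. Their maximum $\varphi$ is $\Gamma_p$-invariant, and
equals $-\nu_c(P)$ on $c$.

By Proposition~\ref{propPsh}, there are forms $f_i\in M_{k'}(\Gamma(Np^m))$ such that
$\frac1{k'}\log\max_i\|f_i\|$ is within $\varepsilon$ of $\varphi\circ\pi$. Let $f'$ be a
generic combination of the $f_i$ for the norms given by the finitely many points
$\gamma\xi_m$. By \eqref{eqGauss}, the number $v(f'|\gamma)/k'$ is within $\varepsilon$ of
$\nu_c(P)$ whenever $x_\gamma\in c$. As $v$ is additive on products, the product $f$ of
the $f'|\sigma$, for $\sigma\in\Gamma(Np^m)\backslash\Gamma$, has the required property.
\end{proof}

\subsection{From modular forms to polynomials}

We bound $f$ by an obstacle defined on $\Fl$. By orthogonality and proportionality, the
polynomials under this obstacle already account for almost all the available volume of
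modular forms. If $f$ did better at one cusp, its multiples would provide more.

\begin{proposition}\label{propFtoP}
Let $f\in M_k(\Gamma)$ be nonzero, $c_0\in\mathfrak C$ and $\varepsilon>0$. There are
$l\geq1$ and $P\in V_l$ such that
\[
\nu_c(P)\geq\nu_c(f)-\varepsilon\quad\text{for all }c\in\mathfrak C,
\qquad\text{and}\qquad\nu_{c_0}(P)\leq\nu_{c_0}(f)+\varepsilon .
\]
\end{proposition}

\begin{proof}
Put $u=\frac1k\log\|f\|$. Choose a continuous function $\psi_0$ on $\Fl$ equal to
$-\nu_c(f)+\varepsilon/2$ on each $c$. The subset $\{u\geq\psi_0\circ\pi\}$ of $X_\infty$
is compact, and by \eqref{eqNu} its image under $\pi$ does not meet $\Omega$. Add to
$\psi_0$ a nonnegative continuous function which vanishes on $\Omega$ and is large on
this image, then approximate from above. We obtain a model function $\psi$ on $\Fl$ with
\[
u\leq\psi\circ\pi\quad\text{on }X_\infty,\qquad\qquad
\psi\leq-\nu_c(f)+\varepsilon\quad\text{on each }c .
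\]
Increase $m$ so that $\psi$ is $K_m$-invariant. Choose integers $\Lambda\geq\Lambda_0$
and $\beta$ such that $|\psi|<\Lambda$ and $\beta k\varepsilon\geq4\Lambda$. Then choose
\begin{equation}\label{eqEps}
0<\varepsilon'<\frac{\Lambda}{(\beta k+1)^{d+1}\deg(X_m/X_0)} .
\end{equation}

Apply Theorem~\ref{thOrth} on $\Fl$ to $\psi$ and $\varepsilon'$. Let $\varphi$ be the
maximum of $-\Lambda$ and of the $K_m$-translates of the resulting function $\varphi_0$.
It is a $K_m$-invariant Fubini--Study function, with $-\Lambda\leq\varphi<\psi$ and
$\int(\psi-\varphi)\mu_\varphi\leq\varepsilon'$. We still write $\varphi$ and $\psi$ for
their composites with $\pi$. On $X_m$, the function $\varphi$ is psh by
Proposition~\ref{propPsh}, hence so is $w=\max(u,\varphi)$. Since
$\varphi\leq w\leq\psi$, Proposition~\ref{propMA} gives
\begin{equation}\label{eqSmall}
\int_{X_m}(w-\varphi)\,\mu_\varphi\;\leq\;\int_{X_m}(\psi-\varphi)\,\mu_\varphi
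\;=\;\int_\Fl(\psi-\varphi)\,\mu_\varphi\;\leq\;\varepsilon' .
\end{equation}

Let $y=\gamma\xi$ with $x_\gamma\in c_0$. We claim that $\varphi(y)>u(y)-\varepsilon$.
Suppose not. For $b\geq1$, put $n=(\beta k+1)b$ and consider the forms
\[
s=f^{\beta b}\,t\in\HH^0(X_m,\omega^n),\qquad t\in M_b(\Gamma(N)).
\]
From $u\leq w$, $-\Lambda\leq w$ and \eqref{eqLevelN} we get
$\|s\|_{nw}\leq p^{2b\Lambda}\|t\|(y)$. Evaluating at $y$, we get
\[
\|s\|_{n\varphi}\;\geq\;p^{\,\beta bk\varepsilon-b\Lambda}\,\|t\|(y)\;\geq\;
p^{3b\Lambda}\,\|t\|(y).
\]
Thus $\|\cdot\|_{n\varphi}\geq p^{b\Lambda}\|\cdot\|_{nw}$ on a subspace of dimension
$\dim M_b(\Gamma(N))$, while $\|\cdot\|_{n\varphi}\geq\|\cdot\|_{nw}$ on the whole space.
Determinant norms are multiplicative in exact sequences \cite[\S2]{BE}. The limit in
Theorem~\ref{thHS} is therefore at least
\[
\lim_{b\to\infty}\frac{b\Lambda\,\dim\HH^0(X_0,\omega^b)}{n\,\dim\HH^0(X_m,\omega^n)}
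=\frac{\Lambda}{(\beta k+1)^{d+1}\deg(X_m/X_0)} .
\]
This contradicts \eqref{eqEps} and \eqref{eqSmall}, and proves the claim.

By \eqref{eqGauss}, the claim says that $\varphi(x_\gamma)>-\nu_{c_0}(f)-\varepsilon$.
Among the polynomials of degree $l$ which define $\varphi$, let $P$ be one of largest norm
at $x_\gamma$. Then $\nu_{c_0}(P)\leq\nu_{c_0}(f)+\varepsilon$. The other inequalities
follow from $\frac1l\log\|P\|\leq\varphi<\psi$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thMain}
For every congruence subgroup $\Gamma\subset\Sp(\Z)$, the sets
\[
\{\nu(f)\ :\ k\geq1,\ 0\neq f\in M_k(\Gamma)\}\qquad\text{and}\qquad
\{\nu(P)\ :\ l\geq1,\ 0\neq P\in V_l\}
\]
have the same closure in $\R^{\mathfrak C}$. This closure is convex and depends only on
$\Gamma_p$.
\end{theorem}

\begin{proof}
One inclusion is Proposition~\ref{propPtoF}. Conversely, given $f$ and $\varepsilon$,
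Proposition~\ref{propFtoP} provides a polynomial for each $c_0$. Raising these polynomials
to powers does not change $\nu$, so we may assume that they have the same degree. A
generic combination $P$, for the supremum norms on the orbits, satisfies
$|\nu_c(P)-\nu_c(f)|\leq\varepsilon$ for all $c$. Convexity follows by taking products of
modular forms.
\end{proof}

\begin{remark}\label{remAlg}
The function $\nu$ is locally constant on $M_k(\Gamma)\setminus\{0\}$. One may therefore
restrict to forms with algebraic Fourier coefficients.
\end{remark}

\section{Denominators}

\subsection{Integer-valued polynomials on symmetric matrices}

Let $r\geq1$ and let $Z$ be the generic symmetric $r\times r$ matrix. Denote by
$V_{r,l}$ the $\Cp$-span of the products of $l$ minors of $Z$, of all sizes, the empty
minor being $1$. This is the space $V_l$ in genus $r$, read in the chart $\binom1Z$. The
homogeneous part of degree $rl$ of $Q\in V_{r,l}$ has the form $a(Q)\det(Z)^l$, and
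$a(Q)$ is the value of $Q$ at the point $\binom01$.

\begin{definition}
We let $\delta_r=\delta_r(p)$ be the supremum of $-v(a(Q))/l$, over all $l\geq1$ and all
$Q\in V_{r,l}$ such that $|Q|\leq1$ on $\Sym_r(\Z_p)$. We put $\delta_0=0$.
\end{definition}

To bound $\delta_r$ from above we restrict to the period domain of a Hilbert modular
variety at an inert prime. Let $\cO_r$ be the ring of integers of the unramified extension
of $\Q_p$ of degree $r$, and $\sigma$ its Frobenius automorphism. Put
\[
T=\{(x,\sigma x,\dots,\sigma^{r-1}x)\ :\ x\in\cO_r\}\subset\Cp^r,
\qquad\theta_r=1+p^{-1}+\dots+p^{1-r}.
\]

\begin{lemma}\label{lemHilbert}
Let $Q\in\Cp[z_0,\dots,z_{r-1}]$ have degree at most $l$ in each variable, and let $a$ be
its coefficient of $(z_0\cdots z_{r-1})^l$. If $|Q|\leq1$ on $T$, then
$v(a)\geq-l\theta_r/(p-1)$.
\end{lemma}

\begin{proof}
We may assume $a\neq0$. Give $\Cp^r$ the maximum norm, and consider the polynomial map
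\[
\Phi(z)_i=\frac{z_{i+1}-z_i^p}p\qquad(i\in\Z/r\Z).
\]
It is finite and flat, and it induces on $T$ the Fermat quotient
$x\mapsto(\sigma x-x^p)/p$. If $\|z\|>1$, then $\|\Phi(z)\|=p\|z\|^p$.

We first show that $\|\Phi^n(z)\|\leq1$ implies that $z$ is within $p^{-n}$ of $T$. If
$\|\Phi(z)\|\leq1$, then $\|z\|\leq1$ and $z_{i+1}\equiv z_i^p$ modulo $p$. So $z_0$ is
congruent modulo $p$ to a root of $X^{p^r}-X$, and $z$ lies in a closed ball of radius
$p^{-1}$ centred on $T$. On such a ball, $\Phi$ multiplies distances by $p$. It maps the
points of $T$ in the ball onto $T$, because an isometric self-map of a compact metric space
is surjective. The assertion follows by induction on $n$.

Next, say that $w\in\Cp^r$ is \emph{steep} if $|w_{r-1-j}|\leq\|w\|^{p^{-j}}$ for
$0\leq j<r$. Suppose that $R=\|z\|>1$ and that $w=\Phi(z)$ is steep. We claim that
\begin{equation}\label{eqSteep}
|z_{r-1-j}|=R^{\,p^{-j}}\qquad(0\leq j<r),
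\end{equation}
so that $z$ is steep too. Indeed $|w_{r-1}|=\|w\|=pR^p$, whence $|z_{r-1}|=R$. For
$j\geq1$ we have
\[
|z_{r-j}-z_{r-1-j}^p|\;\leq\;p^{-1}(pR^p)^{p^{-j}}\;<\;R^{\,p^{1-j}},
\]
and \eqref{eqSteep} follows by induction on $j$.

Choose $n\geq1$ such that $|Q|\leq1$ within distance $p^{-n}$ of $T$. Let $S(s)$ be the
product of the values $Q(z)$ over the solutions of $\Phi^n(z)=(0,\dots,0,s)$, counted with
multiplicities. It is a polynomial in $s$, since $\Phi^n$ is finite and flat. It is bounded
by one for $|s|\leq1$, so its coefficients are integral.

If $|s|$ is large, every solution satisfies $R=\|z\|>1$ and
$|s|=p^{(p^n-1)/(p-1)}R^{\,p^n}$. The point $(0,\dots,0,s)$ is steep, so every solution
satisfies \eqref{eqSteep}. All its coordinates are large, and therefore
\[
|Q(z)|=|a|\,R^{\,l\theta_r}
=|a|\,p^{-l\theta_r(1-p^{-n})/(p-1)}\,|s|^{\,l\theta_r/p^n}.
\]
Since the leading coefficient of $S$ is integral, we get
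$|a|\leq p^{\,l\theta_r/(p-1)}$.
\end{proof}

\begin{proposition}\label{propDelta}
For all $r\geq1$ one has
\[
\sum_{i=1}^r\frac1{p^i-1}\;\leq\;\delta_r\;\leq\;\frac{\theta_r}{p-1}
\;<\;\frac p{(p-1)^2}.
\]
Moreover $\delta_1=1/(p-1)$ and $\delta_2=(p+1)/(p(p-1))$.
\end{proposition}

\begin{proof}
Let $(b_j)$ be a basis of $\cO_r$ over $\Z_p$, and let $U=(\sigma^ib_j)_{i,j}$. The
determinant of $U$ is a unit. The linear map $z\mapsto{}^tU\diag(z)U$ sends $T$ into
$\Sym_r(\Z_p)$, the entries being traces. By the Cauchy--Binet formula, it pulls back each
minor to a polynomial of degree at most one in each $z_i$. The upper bound now follows from
Lemma~\ref{lemHilbert}.

Let $H$ be an $r\times r$ matrix over $\Z_p$, not necessarily symmetric. Then $\det(Z+H)$
lies in $V_{r,1}$ and its coefficient $a$ is $1$. Let $Q_n$ be the product of the
$\det(Z+H+S)$, where $S$ runs through representatives of $\Sym_r(\Z/p^n\Z)$, and let $l$ be
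the number of factors. On $\Sym_r(\Z_p)$, the function $v(Q_n)/l$ is at least the mean of
$\min(n,v(\det(H+S)))$. Letting $n$ tend to infinity, we obtain
\[
\delta_r\;\geq\;\int_{\Sym_r(\Z_p)}v(\det(H+S))\,dS .
\]
The average of the right side over $H$ is the mean of $v(\det)$ over all $r\times r$
matrices. The minimal valuation of the entries of the first column has mean $1/(p^r-1)$, so
by row reduction and induction this average is $\sum_{i\leq r}1/(p^i-1)$. This gives the
lower bound and the value of $\delta_1$.

For $r=2$, take $H=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then
$\det(H+S)=s_{11}s_{22}-s_{12}(s_{12}+1)$. This quadric is smooth modulo $p$ and has
$p^2+p$ points over $\mathbb F_p$. The integral is thus
$\sum_{j\geq1}(p^2+p)p^{-2-j}=(p+1)/(p(p-1))$, which equals the upper bound.
\end{proof}

\subsection{The optimal bound}

Let $n\geq1$ and $x=\binom AC\in\Omega$. Let $p^{e_1},\dots,p^{e_g}$ be the elementary
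divisors of $C$, with $0\leq e_i\leq\infty$. Put
\[
r(x)=\#\{i\ :\ e_i<n\}\qquad\text{and}\qquad\lambda(x)=\sum_{e_i<n}(n-e_i).
\]
Recall that $\Gamma_0(p^n)$ is the subgroup of $\Sp(\Z)$ defined by $C\equiv0$ modulo $p^n$.
The functions $r$ and $\lambda$ are invariant under its closure.

\begin{theorem}\label{thDen}
Let $N$ be prime to $p$, and suppose that $\Gamma(Np^n)\subset\Gamma\subset\Gamma_0(p^n)$.
For every $\gamma\in\Sp(\Z)$, every $k\geq1$ and every $f\in M_k(\Gamma)$, one has
\[
v(f|\gamma)\;\geq\;v(f)-k\,\big(\lambda(x_\gamma)+\delta_{r(x_\gamma)}\big).
\]
For each such $\Gamma$ and $\gamma$, the constant $\lambda(x_\gamma)+\delta_{r(x_\gamma)}$ is
the smallest with this property.
\end{theorem}

\begin{proof}
The orbit of $x_1$ is $c_\infty=\{\binom1{p^nZ}:Z\in\Sym_g(\Z_p)\}$. By
Theorem~\ref{thMain}, it suffices to prove that, for every $x=\binom AC\in\Omega$,
\[
\sup\{-v(P(x))/l\ :\ l\geq1,\ P\in V_l,\ \|P\|\leq1\text{ on }c_\infty\}
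=\lambda(x)+\delta_{r(x)} .
\]
Put $P'\binom AC=P\binom A{p^nC}$. The map $P\mapsto P'$ is an automorphism of $V_l$, and
the condition on $P$ says that $\|P'\|\leq1$ on
$c'=\{\binom1Z:Z\in\Sym_g(\Z_p)\}$.

The Levi subgroup $\GL_g(\Z_p)$ preserves $c_\infty$. We may therefore assume that
$C=\diag(p^{e_i})$, with $e_i<n$ exactly for $i\leq r=r(x)$. Write
\[
\binom A{p^{-n}C}=\binom{A'}{C'}\cdot\diag\big(p^{\min(e_i-n,0)}\big).
\]
The first $r$ columns of $A'$ vanish modulo $p$, and those of $C'$ are the first $r$ basis
vectors. The last $g-r$ columns of $A'$ are those of $A$. They are independent modulo $p$,
because the corresponding columns of $C$ vanish modulo $p$. Hence $x'=\binom{A'}{C'}$ is a
point of $\Omega$, the matrix $A'$ has rank $g-r$ modulo $p$, and
\[
v(P(x))=v(P'(x'))-l\,\lambda(x).
\]

The subgroup of $\Sp(\Z_p)$ defined by $B\equiv0$ modulo $p$ preserves $c'$. By the Bruhat
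decomposition and Hensel's lemma, it is transitive on the points whose upper block has rank
$g-r$ modulo $p$. So we may take $A'=\diag(0_r,1_{g-r})$ and $C'=\diag(1_r,0_{g-r})$. Then
$P'(x')=a(Q)$, where $Q\in V_{r,l}$ is the restriction of $P'\binom1Z$ to the matrices $Z$
supported in the upper left $r\times r$ block. If $\|P'\|\leq1$ on $c'$, then $|Q|\leq1$ on
$\Sym_r(\Z_p)$. Conversely, every such $Q$ is obtained, by viewing it as a function of the
upper left block of $Z$. The supremum of $-v(P'(x'))/l$ is therefore $\delta_r$.
\end{proof}

Proposition~\ref{propDelta} shows that $\delta_r\leq\delta_g+1$ for $r<g$. The largest value
of the constant is thus $ng+\delta_g$, reached when $C$ is invertible modulo $p$. The
corollary of the introduction follows by varying $p$ and the embedding of $\overline\Q$ in
$\Cp$. One uses the classical principle at the primes not dividing $M$, and
Remark~\ref{remAlg} for optimality.

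\begin{remark}
For $g=p=2$, the bound is attained by a classical form \cite{AI}. In terms of theta
constants, put $f=2^{-14}(\theta_{0100}^4-\theta_{0110}^4)^2\in M_4(\Gamma(2))$. One has
$\theta_{0100}=a+b$ and $\theta_{0110}=a-b$, where $a$ and $b$ have even coefficients. Hence
$\theta_{0100}^4-\theta_{0110}^4=8ab(a^2+b^2)$ is divisible by $2^7$, and $v(f)\geq0$. The
transform of $f$ by $\tau\mapsto-\tau^{-1}$ has constant term $2^{-14}$, and indeed
$14=4\,(2+\delta_2(2))$.
\end{remark}

\end{document}
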